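\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{conj}[cor]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[cor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sy}{\mathcal S_n}
\newcommand{\Hm}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Partial regularity for $\sigma_k$ equations]{Partial regularity for $\sigma_k$ equations and the $\sigma_k$-Yamabe problem in the negative cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Lipschitz viscosity solution of $\sigma_k(\nabla^2u+A(x,u,du))=f(x,u,du)>0$ on a Riemannian $n$-manifold is smooth outside a closed set of Hausdorff dimension at most $n-\frac13$. The data are only required to be smooth. This gives partial regularity, for every $k$, for the $\sigma_k$-Loewner--Nirenberg problem and the $\sigma_k$-Yamabe problem in the negative cone. Following a scheme of Armstrong, Silvestre and Smart, we feed an estimate for the oscillation of the Hessian into Savin's theorem on flat solutions. For the $k$-Hessian equation in $\R^n$ we prove that the singular set has zero $(n-1)$-dimensional measure, and this dimension is optimal for $k\geq3$.
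\end{abstract}

\maketitle

\section{Introduction}\label{I}

The subject of this paper is the singular set of viscosity solutions of
\begin{equation}\label{eq}
\sigma_k\big(\nabla^2u+A(x,u,du)\big)=f(x,u,du)
\end{equation}
on an $n$-dimensional Riemannian manifold with metric $g$. Here $2\le k\le n$, and $\sigma_k$ is the $k$th elementary symmetric function of the eigenvalues with respect to $g$. The metric, the symmetric tensor $A$ and the function $f>0$ are smooth. We consider the elliptic branch of the equation, which is described in Section~\ref{P}.

Our main example comes from conformal geometry. If $n\geq3$ and $A_g$ is the Schouten tensor of $g$, then prescribing the $\sigma_k$-curvature of $e^{2u}g$ in the negative cone amounts to solving
\begin{equation}\label{yam}
\sigma_k\big(\nabla^2u-du\otimes du+\tfrac12|du|^2g-A_g\big)=f(x)e^{2ku}.
\end{equation}
Gursky and Viaclovsky \cite{GV} obtained $C^1$ estimates for \eqref{yam}, and Lipschitz viscosity solutions on closed manifolds are constructed in \cite{LN}. Gonz\'alez, Li and Nguyen \cite{GLN} proved that the $\sigma_k$-Loewner--Nirenberg problem, in which $u$ tends to $+\infty$ at the boundary of a smooth bounded domain of $\R^n$, has a unique locally Lipschitz solution. Full regularity is false. On an annulus the gradient jumps across a sphere \cite{LN}, and the solution fails to be differentiable whenever the boundary is disconnected \cite{LNX}.

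\medskip

One is thus led to ask how large the singular set can be. By the \emph{singular set} $\Sigma$ of $u$ we mean the closed set of points having no neighborhood in which $u$ is smooth. Li, Nguyen and Xiong \cite{LNX} proved that the Loewner--Nirenberg solution is smooth near the boundary. Wu \cite{Wu} proved that $\Sigma$ is Lebesgue null for Lipschitz solutions of \eqref{yam} if $k=n$, or if $k>n/2$ and $g$ is conformally flat, and obtained a conditional result on other manifolds for $k>n/2$. We are not aware of a partial regularity theorem for \eqref{yam} when $k\le n/2$, nor of a bound below $n$ on the dimension of $\Sigma$ for any $k\geq2$. We prove both.

\begin{thm}\label{main}
Let $2\le k\le n$ and let $u$ be a locally Lipschitz viscosity solution of \eqref{eq}. Then the singular set of $u$ has Hausdorff dimension at most $n-\frac13$.
\end{thm}

No sign or convexity condition is placed on the dependence of $A$ and $f$ on the gradient. In particular, the theorem applies to all of the solutions of \eqref{yam} mentioned above.

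\medskip

For the $k$-Hessian equation
\begin{equation}\label{hess}
\sigma_k(D^2u)=f(x)\quad\mbox{in }\Omega\subseteq\R^n
\end{equation}
we can determine the optimal dimension. Singular solutions exist when $k\ge3$ \cite{U}. For $k=n$, Mooney \cite{M1} proved that $\Hm^{n-1}(\Sigma)=0$, using the geometry of sections of convex functions. For $3\le k\le n-1$, the best bound known to us for general solutions is $|\Sigma|=0$. It follows from Savin's theorem \cite{S} and almost everywhere twice differentiability, which is due to Chaudhuri and Trudinger \cite{CT} for $k>n/2$ and to Fan \cite{F} in general. (For $k=2$ there is a separate line of work on full regularity; see \cite{SY}.)

\begin{thm}\label{sharp}
Let $2\le k\le n$, let $f$ be smooth and positive, and let $u\in C(\Omega)$ be a viscosity solution of \eqref{hess}. Then $\Hm^{n-1}(\Sigma)=0$. Moreover, the $\ep$-neighborhood of any compact subset of $\Sigma$ has volume $O(\ep)$ as $\ep\to0$.
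\end{thm}

The number $n-1$ cannot be lowered for any $k\geq3$; see Remark~\ref{optimal}.

\medskip

The strategy for Theorem~\ref{main} is taken from Armstrong, Silvestre and Smart \cite{ASS}. For uniformly elliptic equations, they obtain a weak estimate on third derivatives from Lin's inequality \cite{L}. By Savin's theorem, the quantity being estimated must be large near every singular point, and a covering argument converts this into a dimension bound. For recent extensions of their method, see \cite{D,GH}.

Lin's inequality is unavailable for \eqref{eq}, whose ellipticity degenerates when the Hessian is large. We find a substitute in the divergence structure of $\sigma_k$. After freezing $A$ and $f$ on a small ball, a mollification of $u$ is nearly a subsolution. Since $\log\sigma_k$ is strictly concave, the amount by which it exceeds the equation controls the \emph{relative} oscillation of $D^2u$, however degenerate $D^2u$ may be. Integration by parts shows that this amount is small on average. Where the relative oscillations are summable over the scales, $u$ has a second-order expansion and Savin's theorem applies. The result is a kind of fractional differentiability of the Hessian, used much as in Mingione's estimates for elliptic systems \cite{Mi}.

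The proof of Theorem~\ref{sharp} uses the same Lipschitz estimate and integration by parts. There we replace Savin's theorem by the Pogorelov estimate of Chou and Wang \cite{CW}, a regularity criterion which is not available for \eqref{yam}.

\medskip

We do not claim that the exponent $\frac13$ is optimal. The annulus shows that it cannot exceed $1$, and that the conclusion $\Hm^{n-1}(\Sigma)=0$ fails for \eqref{yam}.

\medskip

Section~\ref{P} fixes the notation and lists the results we quote. Sections~\ref{LIP}, \ref{OSC} and~\ref{FL} contain a Lipschitz estimate, the oscillation estimate and the regularity criterion. Theorems~\ref{main} and~\ref{sharp} are proved in Sections~\ref{PR} and~\ref{KH}.

\section{Preliminaries}\label{P}

\subsection*{Notation and hypotheses}
We write $\Sy$ for the symmetric matrices, with the inner product $M\cdot N=\tr(MN)$. Balls are denoted by $B(x,r)$, and $B_r:=B(0,r)$. With $\sigma_0:=1$, put
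\[
\Gamma:=\{M\in\Sy:\sigma_1(M),\dots,\sigma_k(M)>0\},\quad
F:=\Big(\frac{\sigma_k}{\sigma_k(I)}\Big)^{1/k},\quad
m:=\sum_{j=0}^{k-1}\sigma_j .
\]
We use the following algebraic facts, which can be found in \cite{CNS,Ga,W}. The last inequality in (A3) is due to Lin and Trudinger \cite{LT}.
\begin{enumerate}
\item[(A1)] $\Gamma$ is an open convex cone containing the positive definite matrices, and $\sigma_k=0$ on $\partial\Gamma$. On $\Gamma$, the function $F$ is concave and $DF$ is positive definite. If $M,N\in\overline\Gamma$ and $j\le k$, then $\sigma_j(M+N)\ge\sigma_j(M)$. Since $k\geq2$, also $|M|\le\tr M$ on $\overline\Gamma$.
\item[(A2)] If $M\in\Gamma$ and $X\in\Sy$, then $\sigma_k(X-tM)=\sigma_k(M)\prod_{i=1}^k(\alpha_i-t)$ with real $\alpha_i=\alpha_i(X)$. The matrix $X$ lies in $\Gamma$ (in $\overline\Gamma$) exactly when all the $\alpha_i$ are positive (nonnegative).
\item[(A3)] If $M\in\Gamma$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, then $\lambda_k+\dots+\lambda_n>0$, and $\sigma_j(M)\ge\lambda_1\cdots\lambda_j$ for $j<k$. For $i\ge k$ we have $\partial\sigma_k/\partial\lambda_i\ge c(n,k)\sum_l\partial\sigma_k/\partial\lambda_l$.
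\end{enumerate}
By (A3), $\lambda_k>0$ and $\lambda_n\ge-(n-k)\lambda_k$. Hence
\begin{equation}\label{minor}
\mbox{every $j\times j$ minor of $M\in\overline\Gamma$ is bounded by $C\sigma_j(M)$, for $j<k$.}
\end{equation}

For $M\in\Sy$ and $\phi>0$, let $\tau(M,\phi)$ be the unique number $t$ such that $M-tI\in\Gamma$ and $F(M-tI)=\phi$. The function $\tau$ is smooth, and $D_M\tau$ is positive definite with trace one. Since $F(M+tI)\ge F(M)+t$ for $M\in\Gamma$ and $t\ge0$, we have
\begin{equation}\label{tau}
\tau(M+tI,\phi)=\tau(M,\phi)+t,\qquad |\tau(M,\phi)-\tau(M',\phi')|\le|M-M'|+|\phi-\phi'|.
\end{equation}
Note that $\tau(M,\phi)\ge0$ exactly when $M$ belongs to the closed convex set
\[
\mathcal K_\phi:=\{M\in\Gamma:F(M)\ge\phi\}.
\]

All of our results are local. We work in a coordinate ball $B_4$, with $g$ smooth on its closure, and put
\[
S:=g^{-1/2},\qquad Hv:=S\,D^2v\,S,\qquad H^gv:=S\,\nabla^2v\,S.
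\]
Thus $|H^gv-Hv|\le C|Dv|$. We absorb the Christoffel symbols and the factors $S$ into $A$, and replace $f$ by $(f/\sigma_k(I))^{1/k}$. Then \eqref{eq} becomes
\begin{equation}\label{loc}
\tau\big(Hu+A(x,u,Du),\,f(x,u,Du)\big)=0 .
\end{equation}
A continuous function $u$ is a \emph{viscosity solution} if the left side is nonnegative for smooth functions touching $u$ from above, and nonpositive for those touching from below, at the point of contact. This is the usual definition. In the first case it says that the matrix lies in $\Gamma$ and $F\ge f$. In the second, it says that the matrix lies outside $\Gamma$ or $F\le f$.

The constants $c,C>0$ depend on $n$, $k$ and $g$. When a solution $u$ is under discussion, they may also depend on $A$, $f$ and the local Lipschitz norm of $u$.

Fix a smooth $\eta\ge0$ with integral one, compactly supported in $B_2$ and positive on $\overline B_1$. Write $\eta_r:=r^{-n}\eta(\cdot/r)$ and $w_r:=w*\eta_r$.

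\subsection*{Standard results}
The first is the solvability of the Dirichlet problem. It is due to Caffarelli, Nirenberg and Spruck \cite{CNS} for the Euclidean metric, and to Guan \cite{G1,G2} in general.

\begin{prop}\label{dir}
Let $B$ be a ball with $\overline B\subseteq B_4$. Suppose that $\phi>0$ and $\underline v$ are smooth on $\overline B$, with $H^g\underline v\in\Gamma$ and $F(H^g\underline v)\ge\phi$. Then there is $v\in C^\infty(\overline B)$ such that $H^gv\in\Gamma$, $F(H^gv)=\phi$, and $v=\underline v$ on $\partial B$.
\end{prop}

The second is a special case of Savin's theorem \cite{S}.

\begin{prop}\label{savin}
Let $G(M,p,z,x)$ be continuous on $\Sy\times\R^n\times\R\times B_1$ and nondecreasing in $M$, with $G(0,0,0,x)=0$. Suppose that $\|G\|_{C^2}\le N$ and $D_MG\ge N^{-1}I$ on the set where $|M|,|p|,|z|\le1$. Then there is $\ep_0(n,N)>0$ such that every viscosity solution of $G(D^2v,Dv,v,x)=0$ in $B_1$ with $|v|\le\ep_0$ belongs to $C^{2,\alpha}(B_{1/2})$ for some $\alpha>0$.
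\end{prop}

The third is the estimate of Chou and Wang \cite{CW} (see also \cite{W}). It is needed only for Theorem~\ref{sharp}.

\begin{prop}\label{pog}
Let $U\subseteq\R^n$ be a bounded domain and let $v,w$ be smooth on $\overline U$, with $D^2v,D^2w\in\Gamma$. Suppose that $F(D^2v)=\phi>0$, that $w>v$ in $U$, and that $w=v$ on $\partial U$. Then $(w-v)^4|D^2v|\le C$ in $U$, where $C$ depends only on $n$, $k$, $\inf\phi$, $\|\phi\|_{C^2}$ and the $C^1$ norms of $v$ and $w$.
\end{prop}

Finally, we translate the subsolution property into the language of distributions.

\begin{lem}\label{meas}
Suppose that $\tau(Hw+tI,\phi)\ge0$ in the viscosity sense in an open set, for constants $t\in\R$ and $\phi>0$. Then $W:=Hw+tI$ is a matrix-valued Radon measure, and $\int\zeta\,dW\in\mathcal K_\phi$ for every test function $\zeta\ge0$ with integral one.
\end{lem}
\begin{proof}
The set $\mathcal K_\phi$ is the intersection of the half-spaces $\{X:DF(M)\cdot X\ge\phi\}$ over $M\in\Gamma$. Each of these gives a linear, uniformly elliptic inequality for $w$ with smooth coefficients. Such an inequality holds in distributions if it holds in the viscosity sense \cite{I}. This proves the second assertion. By (A1), the distribution $\tr W$ is nonnegative and dominates every entry of $W$, which gives the first.
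\end{proof}

\section{Lipschitz estimate}\label{LIP}

To freeze the coefficients of \eqref{loc}, we must bound the oscillation of $Du$ on a ball by the distance from $u$ to an affine function. The interior gradient estimates of \cite{T,CW} require a Lipschitz right side. We need a version that tolerates bounded errors in the Hessian.

\begin{prop}\label{lip}
Let $h$ be bounded and continuous in $B(x_0,R)\subseteq B_4$, and let $\mu,b\ge0$. Suppose that, in the viscosity sense,
\begin{equation}\label{rough}
Hh+(\mu+b|Dh|)I\in\overline\Gamma\qquad\mbox{and}\qquad Hh-(\mu+b|Dh|)I\notin\Gamma ,
\end{equation}
where the first condition is tested from above and the second from below. Then
\[
\Lip\big(h,B(x_0,R/2)\big)\le C\big(R^{-1}\osc h+\mu R\big),
\]
where $C$ depends also on $b$.
\end{prop}

If $u$ is a Lipschitz solution of \eqref{loc} and $P$ is a quadratic polynomial, then $h=u-P$ satisfies \eqref{rough} with $b=0$ and $\mu=C(1+|D^2P|)$.

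The proof is by the method of Ishii and Lions \cite{IL}, with the reflection familiar from coupling arguments \cite{LR}. The next lemma takes the place of uniform ellipticity. It rests on the same inequality as the gradient estimates of \cite{T,CW}.

\begin{lem}\label{rank}
There is $c_0(n,k)>0$ such that, if $X\in\Gamma$, $|e|=1$ and $Xe\cdot e\le-t<0$, then $X+t\,e\otimes e-c_0tI\in\Gamma$.
\end{lem}
\begin{proof}
Consider any $M\in\Gamma$ with $Me\cdot e\le0$. In an eigenbasis ordered as in (A3), let $\beta:=\sum_{i\ge k}e_i^2$. Then
\[
0\ge Me\cdot e\ge(1-\beta)\lambda_k-\beta(n-k)\lambda_k,
\]
so $\beta\ge1/(n-k+1)$. Hence, by (A3), $D\sigma_k(M)e\cdot e\ge c_0\tr D\sigma_k(M)$ for some $c_0(n,k)>0$.

Now let $M_s:=X+s(e\otimes e-c_0I)$ for $0\le s\le t$. We have $M_se\cdot e\le0$, so $\sigma_k(M_s)$ is nondecreasing as long as $M_s\in\Gamma$. Therefore $M_s$ cannot reach $\partial\Gamma$.
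\end{proof}

\begin{proof}[Proof of Proposition~\ref{lip}]
After a rescaling, which preserves the bounds on $S$, we may assume that the ball is $B_1$ and that $\osc h+\mu\le1$. Let $\omega(s):=s-\frac14s^{3/2}$. We claim that, for a large constant $L$ and every $z\in B_{1/2}$,
\[
\Phi(x,y):=h(x)-h(y)-L\omega(|x-y|)-16|x-z|^2-16|y-z|^2\le0\quad\mbox{in }B_1\times B_1.
\]
The proposition then follows by taking $y=z$.

If the claim fails, $\Phi$ has a positive maximum at a point with $x,y\in B(z,\frac14)$. There $s:=|x-y|$ satisfies $0<s\le2/L$. Put $e:=(x-y)/s$ and $t:=Ls^{-1/2}$, so that $t\ge cL^{3/2}$. The theorem on sums \cite[Theorem 3.2]{CIL} gives matrices $X,Y$ with the following properties. The matrix $X+32I$ belongs to a limiting superjet of $h$ at $x$, and $Y-32I$ to a limiting subjet at $y$, both with gradients of length at most $L+8$. Moreover, for all $\xi,\xi'\in\R^n$,
\begin{equation}\label{sums}
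X\xi\cdot\xi-Y\xi'\cdot\xi'\le-\tfrac3{16}t\,(d\cdot e)^2+\tfrac Ls\,|d-(d\cdot e)e|^2+|d|^2,\qquad d:=\xi-\xi'.
\end{equation}
Set $X':=S(x)XS(x)$ and $Y':=S(y)YS(y)$. By \eqref{rough},
\begin{equation}\label{XY}
X'':=X'+CLI\in\Gamma\qquad\mbox{and}\qquad Y'-CLI\notin\Gamma .
\end{equation}

Let $\hat e$ be the unit vector such that $S(x)\hat e=\beta e$ with $\beta>0$, and note that $c\le\beta\le C$. Taking $\xi=\beta e$ and $\xi'=0$ in \eqref{sums}, we get $X''\hat e\cdot\hat e\le-ct$ when $L$ is large.

Next let $O:=I-2\hat e\otimes\hat e$. For a unit vector $a$, take $\xi=S(x)a$ and $\xi'=S(y)Oa$. Then $d$ differs from $2\beta(a\cdot\hat e)e$ by at most $Cs$. Since $Ls\le2$ and $ts^2\le2$, inequality \eqref{sums} gives
\[
OY'O\ge X'+ct\,\hat e\otimes\hat e-CI .
\]
We may use the same $c$ in the last two bounds. Since $t\ge cL^{3/2}$, for large $L$ we obtain
\[
O(Y'-CLI)O\ge X''+ct\,\hat e\otimes\hat e-c_0ctI ,
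\]
where $C$ is the constant in \eqref{XY}. The right side lies in $\Gamma$ by Lemma~\ref{rank}. As $O$ is orthogonal, this contradicts \eqref{XY}.
\end{proof}

As in Shankar and Yuan \cite{SY}, the gradient estimate allows us to pass from integral to uniform bounds.

\begin{cor}\label{L1}
If $h$ is as in Proposition~\ref{lip} with $b=0$, then for every $0<\ep\le c$,
\[
\sup_{B(x_0,R/2)}|h|\le C\ep^{-n}\fint_{B(x_0,R)}|h|+C\ep\mu R^2 .
\]
\end{cor}
\begin{proof}
Let $d(x):=R-|x-x_0|$ and $N:=\sup d^n|h|$. Fix $x$ and write $d=d(x)$. Since $|h|\le2^nNd^{-n}$ in $B(x,d/2)$, the Lipschitz constant of $h$ in $B(x,d/4)$ is at most $C(Nd^{-n-1}+\mu d)$. Comparing $h(x)$ with the average of $h$ over $B(x,\ep d)$ gives
\[
d^n|h(x)|\le C\ep^{-n}\int_{B(x_0,R)}|h|+C\ep\big(N+\mu R^{n+2}\big).
\]
Take the supremum over $x$ and absorb the term $C\ep N$.
\end{proof}

\section{Oscillation estimate for the Hessian}\label{OSC}

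If the Hessian of $w$ is a measure, we define its relative oscillation by
\[
E(w,x,r):=\inf_{M\in\Sy}\frac{|D^2w-M\,dy|\big(B(x,r)\big)}{r^n(1+|M|)} .
\]
The following estimate plays the role of the $W^{3,\ep}$ estimate in \cite{ASS}.

\begin{prop}\label{osc}
There is a constant $R_0>0$ for which the following holds. Let $x_0\in B_1$, $0<R\le R_0$, $R\le\rho\le1$ and $r:=R^2$. Let $\phi\in[\Lambda^{-1},\Lambda]$ be a constant. Suppose that $\Lip(w,B(x_0,4R))\le\rho$ and that
\begin{equation}\label{frozen}
-\rho\le\tau(Hw,\phi)\le\rho\quad\mbox{in }B(x_0,4R)
\end{equation}
in the viscosity sense. Then $Hw_r+C_0I\in\Gamma$ in $B(x_0,R)$, and
\[
\int_{B(x_0,R/4)}\min\{1,E(w,x,r)^2\}\,dx\le C\rho\int_{B(x_0,R)}m(Hw_r+C_0I)\,dx .
\]
The constants $C_0$ and $C$ depend also on $\Lambda$.
\end{prop}

It matters that the right side involves $m(Hw_r+C_0I)$, and not a power of $\rho/R$. This quantity can be summed over many small balls, which is why the exponent in Theorem~\ref{main} does not depend on $k$ or $n$.

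\medskip

The proof requires two lemmas. The first is a variant of the integral estimates of Trudinger and Wang \cite{TW}.

\begin{lem}\label{parts}
Let $v^0,v^1$ be smooth in $B(x_0,R)\subseteq B_4$, with $Hv^0,Hv^1\in\overline\Gamma$ and $|v^1-v^0|\le\delta R^2$. Let $\chi$ be a standard cutoff function, equal to one on $B(x_0,R/4)$ and supported in $B(x_0,R/2)$. Then
\begin{gather}
\int_{B(x_0,R/2)}m(Hv^0+Hv^1)\le C\int_{B(x_0,R)}m(Hv^1),\label{pa}\\
\Big|\int\chi\,\big(\sigma_k(Hv^1)-\sigma_k(Hv^0)\big)\Big|\le C\delta\int_{B(x_0,R)}m(Hv^1),\label{pb}
\end{gather}
where $C$ depends also on an upper bound for $\delta$.
\end{lem}
\begin{proof}
Let $1\le j\le k$. By the Cauchy--Binet formula, $\sigma_j(SMS)$ is a sum of terms $a(x)\Delta(M)$, where $a$ is smooth and $\Delta$ is a $j\times j$ minor. For smooth $v$, the matrix $\Delta^{pq}:=(\partial\Delta/\partial M_{pq})(D^2v)$ is divergence free in each index. Its nonzero entries are, up to sign, minors of $D^2v$ of order $j-1$. With $v^t:=(1-t)v^0+tv^1$ and a test function $\zeta$, two integrations by parts give
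\[
\int\zeta a\,\big(\Delta(D^2v^1)-\Delta(D^2v^0)\big)=\int_0^1\!\!\int(v^1-v^0)\,\Delta^{pq}(D^2v^t)\,\partial_{pq}(\zeta a)\,dx\,dt .
\]
By \eqref{minor} and (A1), $|\Delta^{pq}(D^2v^t)|\le C\sigma_{j-1}(Hv^0+Hv^1)$. Thus, if $\zeta$ is a cutoff function at scale $R$,
\begin{equation}\label{pj}
\Big|\int\zeta\,\big(\sigma_j(Hv^1)-\sigma_j(Hv^0)\big)\Big|\le C\delta\int_{\supp\zeta}\sigma_{j-1}(Hv^0+Hv^1).
\end{equation}
Apply this to the pair $v^0+v^1$ and $2v^1$, and use (A1) once more, to get
\[
\int\zeta\,\sigma_j(Hv^0+Hv^1)\le2^j\int\zeta\,\sigma_j(Hv^1)+C\delta\int_{\supp\zeta}\sigma_{j-1}(Hv^0+Hv^1).
\]
Induction on $j$, with nested cutoff functions, yields \eqref{pa}. Then \eqref{pb} follows from \eqref{pj} with $j=k$.
\end{proof}

The second lemma is a quantitative form of Jensen's inequality. Its constant does not deteriorate as $M/|M|$ approaches $\partial\Gamma$.

\begin{lem}\label{jensen}
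Let $W$ be a matrix-valued measure on $B(x,2r)$ whose averages against smooth, compactly supported probability densities lie in $\mathcal K_\phi$. Put $M:=(W*\eta_r)(x)$ and $d:=\log(F(M)/\phi)\geq0$. Then
\[
\int\eta_r(x-y)\,d|W-M\,dy|\le C|M|\,(d^{1/2}+d).
\]
\end{lem}
\begin{proof}
By mollification and the lower semicontinuity of the total variation, we may assume that $W$ is a smooth function with values in $\mathcal K_\phi$. Let $\langle\cdot\rangle$ denote the average with weight $\eta_r(x-\cdot)$, and let $\alpha_i(y)>0$ be the numbers in (A2) for $X=W(y)$.

The sum $\sum_i\alpha_i(X)$ is linear in $X$ and equals $k$ at $X=M$. Hence $\langle\sum_i\alpha_i\rangle=k$. Also,
\[
\sum_i\log\alpha_i=k\log\frac{F(W)}{F(M)}\ge-kd .
\]
Therefore $\langle\sum_i(\alpha_i-1-\log\alpha_i)\rangle\le kd$. With $s:=\max_i|\alpha_i-1|$, this implies $\langle\min\{s,s^2\}\rangle\le Cd$, and so $\langle s\rangle\le C(d^{1/2}+d)$.

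By (A2), both matrices $sM\pm(W-M)$ lie in $\overline\Gamma$. Their norms are bounded by their traces, so $|W-M|\le s\tr M$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{osc}]
Throughout the proof, balls with no indicated center are centered at $x_0$. Fix $N$ large and $R_0\le\frac1{10}$ small, so that $q:=N|x-x_0|^2$ satisfies $I\le Hq\le CI$ and $I\le H^gq\le CI$ in $B_{4R_0}$.

\smallskip

\emph{Step 1: a subsolution.} By Lemma~\ref{meas}, the averages of the measure $W:=Hw+\rho I$ lie in $\mathcal K_\phi$. Put $M(x):=(W*\eta_r)(x)\in\mathcal K_\phi$. We have
\begin{equation}\label{comm}
|(Hw)*\eta_r-Hw_r|\le C\Lip(w).
\end{equation}
Indeed, the difference at $x$ is the pairing of $D^2w$ with the kernel
\[
y\mapsto\eta_r(x-y)\big(S(y)\otimes S(y)-S(x)\otimes S(x)\big),
\]
whose gradient has $L^1$ norm at most $C$. Thus, for a large constant $C_1$, the function $v^1:=w_r+C_1\rho q$ satisfies
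\begin{equation}\label{v1}
M(x)\le Hv^1(x)\le Hw_r(x)+C_0I\quad\mbox{in }B_R.
\end{equation}
In particular, all three matrices lie in $\Gamma$.

\smallskip

\emph{Step 2: an exact solution.} Let $v$ be the smooth solution of $F(H^gv)=\phi$ in $B_{2R}$, with $H^gv\in\Gamma$ and $v=w_r$ on $\partial B_{2R}$. It exists by Proposition~\ref{dir}, since $w_r+t(q-4NR^2)$ is a subsolution for large $t$.

A smooth function $\psi$ touching $w$ has $|D\psi|\le\rho$ at the point of contact. By \eqref{tau} and \eqref{frozen}, at that point $\tau(H^g\psi,\phi)\ge-C_2\rho$ if $\psi$ touches from above, and $\tau(H^g\psi,\phi)\le C_2\rho$ if it touches from below. On the other hand,
\[
\tau\big(H^g(v-2C_2\rho q),\phi\big)\le-2C_2\rho\qquad\mbox{and}\qquad\tau\big(H^g(v+2C_2\rho q),\phi\big)\ge2C_2\rho .
\]
So $w-v+2C_2\rho q$ has no interior maximum, and $w-v-2C_2\rho q$ has no interior minimum. Since $|w_r-w|\le2\rho r=2\rho R^2$, we conclude that
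\begin{equation}\label{close}
|v-w_r|\le C\rho R^2\quad\mbox{in }B_{2R}.
\end{equation}

The function $v$ satisfies \eqref{rough} with $\mu,b\le C$, and $\osc v\le C\rho R$. By Proposition~\ref{lip}, $|Dv|\le C(\rho+R)\le C\rho$ in $B_R$. After enlarging $C_1$ (and $C_0$ with it), the function $v^0:=v+C_1\rho q$ therefore satisfies $H^gv\le Hv^0\le H^gv+C\rho I$ in $B_R$. Expanding $\sigma_k(H^gv+C\rho I)$ in powers of $\rho$, we obtain
\begin{equation}\label{v0}
Hv^0\in\Gamma\qquad\mbox{and}\qquad\sigma_k(Hv^0)\le\sigma_k(I)\phi^k+C\rho\,m(Hv^0)\quad\mbox{in }B_R.
\end{equation}

\smallskip

\emph{Step 3: the defect is small on average.} Let $d(x):=\log(F(M(x))/\phi)\ge0$. By \eqref{v1} and \eqref{v0},
\[
c\,d\le\sigma_k(M)-\sigma_k(I)\phi^k\le\sigma_k(Hv^1)-\sigma_k(Hv^0)+C\rho\,m(Hv^0).
\]
Multiply by $\chi$ and integrate. In view of \eqref{close}, Lemma~\ref{parts} applies with $\delta=C\rho$, and gives
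\begin{equation}\label{defect}
\int_{B_{R/4}}d\le C\rho\int_{B_R}m(Hv^1)\le C\rho\int_{B_R}m(Hw_r+C_0I).
\end{equation}

\smallskip

\emph{Step 4: the defect controls $E$.} Fix $x\in B_{R/4}$ and define $M'\in\Sy$ by $S(x)M'S(x)=M(x)-\rho I$. Then $|M(x)|\le C(1+|M'|)$. In $B(x,r)$, the measure $W-M(x)$ differs from $S(D^2w-M')S$ by a function bounded by $Cr|M'|$. Lemma~\ref{jensen} therefore gives
\[
E(w,x,r)\le C\big(d(x)^{1/2}+d(x)+r\big).
\]
Hence $\min\{1,E^2\}\le C(d+r^2)$. Since $r^2\le\rho$ and $m\ge1$, the proposition follows from \eqref{defect}.
\end{proof}

\section{Regularity at flat points}\label{FL}

A Lipschitz solution $u$ of \eqref{loc} satisfies $\tau(Hu+CI,c)\ge0$. By Lemma~\ref{meas} its Hessian is a measure, so $E(u,x,r)$ is defined.

\begin{prop}\label{flat}
Let $u$ be a Lipschitz viscosity solution of \eqref{loc} near $x_0$, and let $s_j:=\frac12\,4^{-j}$. If the terms $E(u,x_0,s_j)$, for large $j$, form a convergent series, then $u$ is smooth near $x_0$.
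\end{prop}

We first produce a second-order expansion.

\begin{lem}\label{taylor}
Under the hypotheses of Proposition~\ref{flat}, there is a quadratic polynomial $P$ such that $u(x)=P(x)+o(|x-x_0|^2)$.
\end{lem}
\begin{proof}
Choose summable numbers $\ep_j>0$ and matrices $M_j$ with
\[
|D^2u-M_j\,dy|\big(B(x_0,s_j)\big)\le\ep_js_j^n(1+|M_j|).
\]
Comparing two consecutive inequalities on the smaller ball, we find
\[
|M_{j+1}-M_j|\le C(\ep_j+\ep_{j+1})\big(1+|M_j|+|M_{j+1}-M_j|\big).
\]
For large $j$, the last term can be absorbed. Since $\prod_j(1+C\ep_j+C\ep_{j+1})$ converges, the sequence $M_j$ is bounded, and then it is Cauchy. Its limit $M$ satisfies $|D^2u-M\,dy|(B(x_0,s))=o(s^n)$.

By the Poincar\'e inequality, applied twice, there are quadratic polynomials $P_s$ with Hessian $M$ such that $\fint_{B(x_0,s)}|u-P_s|=o(s^2)$. The affine function $P_s-P_{s/2}$ is then $o(s^2)$ on $B(x_0,s)$. Summing over dyadic scales, we obtain a single polynomial $P$ with $\fint_{B(x_0,s)}|u-P|=o(s^2)$. Corollary~\ref{L1} gives
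\[
\limsup_{s\to0}\,s^{-2}\sup_{B(x_0,s/2)}|u-P|\le C\ep(1+|M|)
\]
for every small $\ep>0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
Write \eqref{loc} as $G(D^2u,Du,u,x)=0$. The function $G$ is smooth and $D_MG$ is positive definite. Testing with $P\pm\ep|x-x_0|^2$ shows that $P$ satisfies the equation at $x_0$. The rescaled function $u^s(y):=s^{-2}(u-P)(x_0+sy)$ solves $G_s=0$ in $B_1$, where
\[
G_s(N,p,z,y):=G\big(D^2P+N,\ DP(x_0+sy)+sp,\ P(x_0+sy)+s^2z,\ x_0+sy\big).
\]
The operator $G_s$ depends smoothly on $s$. At $s=0$ it vanishes on the zero function, and its linearization there is an elliptic operator with constant coefficients and no lower-order terms. By the implicit function theorem, for small $s$ there are solutions $\psi^s$ of $G_s=0$ in $B_1$, with zero boundary values, such that $\psi^s\to0$ in $C^{4,1/2}(\overline B_1)$.

The equation satisfied by $u^s-\psi^s$ fulfills the hypotheses of Proposition~\ref{savin}, with constants independent of $s$. By Lemma~\ref{taylor}, $u^s-\psi^s\to0$ uniformly. Hence $u$ is $C^{2,\alpha}$ near $x_0$, and it is smooth there by the Schauder estimates.
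\end{proof}

\section{Partial regularity}\label{PR}

We now prove Theorem~\ref{main}. We may assume that $u$ is a Lipschitz solution of \eqref{loc} in $B_4$, and it is enough to estimate $\Sigma\cap B_{1/2}$.

We begin by summing Proposition~\ref{osc} over the balls on which the Hessian has little mass. For small $R>0$, let $\{x_i\}$ be a maximal $R/8$-separated subset of $B_{3/4}$. Call the index $i$ \emph{good} if
\[
|D^2u|\big(B(x_i,16R)\big)\le R^{n-1/3}.
\]
Let $U_R$ be the union of the balls $B(x_i,R/4)$ over the good indices.

\begin{lem}\label{sum}
If $R$ is small and $r=R^2$, then
\[
\int_{U_R}\min\{1,E(u,x,r)^2\}\,dx\le Cr^{1/3}.
\]
\end{lem}
\begin{proof}
Fix a good index $i$. By the Poincar\'e inequality, there is an affine function $\ell$ with $\fint_{B(x_i,16R)}|u-\ell|\le CR^{5/3}$. Corollary~\ref{L1} and Proposition~\ref{lip} then give
\begin{equation}\label{grad}
\Lip\big(u-\ell,B(x_i,4R)\big)\le CR^{2/3}.
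\end{equation}
In particular, $|D\ell|\le C$. Define $\phi$, $Q\in\Sy$ and $w$ by
\begin{gather*}
\phi:=f(x_i,u(x_i),D\ell),\qquad S(x_i)QS(x_i)=A(x_i,u(x_i),D\ell),\\
w:=u-\ell+\tfrac12Q(x-x_i)\cdot(x-x_i).
\end{gather*}
By \eqref{grad}, a smooth function touching $u$ in $B(x_i,4R)$ has gradient within $CR^{2/3}$ of $D\ell$ at the point of contact. The functions $S$, $A$ and $f$ are locally Lipschitz, so \eqref{tau} shows that $w$ satisfies the hypotheses of Proposition~\ref{osc} with $\rho=CR^{2/3}=Cr^{1/3}$. Since $D^2w-D^2u=Q$ is bounded, we have $E(u,x,r)\le CE(w,x,r)$.

Let $v:=u_r+C_3|x|^2$. By Lemma~\ref{meas} and \eqref{comm}, if $C_3$ is large then $Hv\in\Gamma$ in $B_2$. We may also arrange that $Hv\ge Hw_r+C_0I$ in $B(x_i,R)$, for every good $i$. Proposition~\ref{osc} now yields
\[
\int_{B(x_i,R/4)}\min\{1,E(u,x,r)^2\}\,dx\le Cr^{1/3}\int_{B(x_i,R)}m(Hv).
\]
The balls $B(x_i,R)$ have bounded overlap and lie in $B_1$. Finally, $\int_{B_1}m(Hv)\le C$, by \eqref{pa} applied in $B_2$ with $v^0=v$ and $v^1=0$.
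\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let
\[
X:=\Big\{x\in B_{1/2}:\limsup_{R\to0}R^{1/3-n}\,|D^2u|\big(B(x,R)\big)>0\Big\}.
\]
Since $|D^2u|$ is a Radon measure, the Vitali covering theorem shows that $X$ has $\sigma$-finite $\Hm^{n-1/3}$ measure.

Put $R_j:=2^{-j}$ and $r_j:=R_j^2$. If $x\in B_{1/2}\setminus X$ and $j$ is large, then every index $i$ with $x\in B(x_i,R_j/8)$ is good. Hence $B(x,r_j/2)\subseteq U_{R_j}$. Fix $\gamma>0$ and define
\[
Z_j:=\big\{x\in B_{1/2}:B(x,r_j/2)\subseteq U_{R_j}\ \mbox{ and }\ E(u,x,r_j/2)>r_j^\gamma\big\}.
\]
By Proposition~\ref{flat}, a singular point of $B_{1/2}\setminus X$ belongs to infinitely many of the sets $Z_j$.

Choose a maximal $r_j$-separated subset of $Z_j$, and let $N_j$ be its cardinality. If $x\in Z_j$ and $y\in B(x,r_j/2)$, then $B(x,r_j/2)\subseteq B(y,r_j)$, and so $E(u,y,r_j)\ge2^{-n}r_j^\gamma$. Lemma~\ref{sum} therefore gives
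\[
N_j\,r_j^{\,n+2\gamma}\le Cr_j^{1/3}.
\]
The set $Z_j$ is covered by $N_j$ balls of radius $r_j$, and $\sum_jN_jr_j^s<\infty$ whenever $s>n-\frac13+2\gamma$. For such $s$, we conclude that $\Hm^s\big((\Sigma\cap B_{1/2})\setminus X\big)=0$. Letting $\gamma\to0$ completes the proof.
\end{proof}

\begin{remark}
The exponent results from a balance of two terms. Declaring a ball good when its Hessian mass is at most $R^{n-a}$ discards a set of codimension $a$. It leaves a freezing error $R^{1-a}=r^{(1-a)/2}$, and the two codimensions agree at $a=\frac13$. The argument uses only the Lipschitz dependence of $A$ on the gradient, and so it ignores the special form of \eqref{yam}.
\end{remark}

\begin{conj}
The singular set of a Lipschitz viscosity solution of \eqref{yam} has Hausdorff dimension at most $n-1$.
\end{conj}

\section{The $k$-Hessian equation}\label{KH}

In this section $g$ is Euclidean. After rescaling, we may assume that $u$ is a viscosity solution of $F(D^2u)=\phi(x)$ in $B_4$, with $\phi$ smooth and positive. It suffices to study $K:=\Sigma\cap\overline B_{1/10}$. We write $N_\ep(K)$ for the open $\ep$-neighborhood of $K$. The plan is to lower the right side near $K$ and to measure how far the solution rises.

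Choose smooth functions $b_j$ converging uniformly to $u$ on $\partial B_2$. For $\zeta\in C_c^\infty(B_{1/4})$ with $0\le\zeta\le1$, Proposition~\ref{dir} provides smooth functions $v_j^\zeta$ such that
\[
D^2v_j^\zeta\in\Gamma\quad\mbox{and}\quad F(D^2v_j^\zeta)=(1-\zeta/2)\phi\quad\mbox{in }B_2,\qquad v_j^\zeta=b_j\quad\mbox{on }\partial B_2 .
\]
By the comparison principle, $v_j^\zeta$ converges uniformly as $j\to\infty$ to a subharmonic function $v^\zeta$, which is nondecreasing in $\zeta$. Testing $u$ against $v_j^0\pm\ep|x|^2$ shows that $v^0=u$. All of these functions are bounded independently of $j$ and $\zeta$. By Proposition~\ref{lip}, they are uniformly Lipschitz on compact subsets of $B_2$.

\begin{lem}\label{rise}
We have $v^\zeta=u$ on $\Sigma\cap B_2$, and
\begin{equation}\label{mass}
c\int\zeta\le\max_{\overline B_2}\,(v^\zeta-u)=\max_{\supp\zeta}\,(v^\zeta-u).
\end{equation}
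\end{lem}
\begin{proof}
The first assertion is a known use of Proposition~\ref{pog}; compare \cite{M2}. Suppose that $v^\zeta(x_0)-u(x_0)=3t>0$. For large $j$, the open set $\{v_j^\zeta-t>v_j^0\}$ lies in a fixed compact subset of $B_2$. Moreover, $v_j^\zeta-t-v_j^0\ge t$ on a fixed ball about $x_0$. Proposition~\ref{pog} bounds $D^2v_j^0$ on that ball, independently of $j$. By the Evans--Krylov and Schauder estimates, $x_0\notin\Sigma$.

Outside $\supp\zeta$, the function $v_j^\zeta-v_j^0\geq0$ solves a linear elliptic equation with no zeroth-order term, and it vanishes on $\partial B_2$. This gives the equality in \eqref{mass}. For the inequality, note that
\[
\sigma_k(D^2v_j^0)-\sigma_k(D^2v_j^\zeta)\ge c\,\zeta .
\]
Also, $\int_{B_1}m(D^2v_j^0)\le C$, by \eqref{pa} applied in $B_2$ to $v_j^0$ and the zero function. Now apply \eqref{pb} in $B_1$ and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
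For a compact set $K'\subseteq K$ and small $\ep>0$, choose $\zeta=\zeta(K',\ep)$ equal to one on $N_\ep(K')$ and supported in $N_{2\ep}(K')$.

\smallskip

\emph{Step 1: the volume bound.} Let $\zeta=\zeta(K,\ep)$. The function $v^\zeta-u$ is uniformly Lipschitz in $B_1$ and vanishes on $K$. By \eqref{mass},
\begin{equation}\label{mink}
0\le v^\zeta-u\le C\ep\qquad\mbox{and}\qquad|N_\ep(K)|\le C\ep .
\end{equation}
This proves the second assertion of the theorem. It also shows that the restriction $\nu$ of $\Hm^{n-1}$ to $K$ is a finite measure.

\smallskip

\emph{Step 2: the slope of $v^\zeta-u$ is small on most of $K$.} Fix $0<\delta<1$. By \eqref{mink}, the nonnegative measures $\Delta v^{\zeta(K,\ep)}$ converge weakly to $\Delta u$ as $\ep\to0$. Since $K$ is compact, we can fix $\ep_0$ so that $w:=v^{\zeta(K,\ep_0)}-u$ satisfies
\begin{equation}\label{lapK}
\Delta w(K)\le\delta^2 .
\end{equation}
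The Laplacian of a Lipschitz subharmonic function gives mass at most $Ct^{n-1}$ to balls of radius $t$. Hence the restriction of $\Delta w$ to $K$ has the form $\theta\nu$, for some $\theta\in L^1(\nu)$. By the Besicovitch differentiation theorem and the upper density bound for $\Hm^{n-1}$, at $\nu$-almost every $x$ we have
\[
\Delta w\big(\overline B(x,t)\big)=(\theta(x)+o(1))\,\nu\big(\overline B(x,t)\big)\qquad\mbox{and}\qquad0<\nu\big(\overline B(x,t)\big)\le Ct^{n-1}
\]
for small $t$. Since $w\ge0$ and $w(x)=0$, the mean value formula reads
\[
0\le\fint_{\partial B(x,s)}w=c_n\int_0^st^{1-n}\,\Delta w\big(\overline B(x,t)\big)\,dt .
\]
It follows that $\theta\ge0$ almost everywhere. Therefore \eqref{lapK} gives $\nu\{\theta>\delta\}\le\delta$. At almost every other point, the spherical mean is at most $C\delta s$ for all small $s$. So, for some $s_0>0$, the compact set
\[
K':=\Big\{x\in K:\fint_{\partial B(x,s)}w\le C\delta s\ \mbox{ for all }0<s\le s_0\Big\}
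\]
satisfies $\nu(K\setminus K')\le2\delta$.

Let $x\in K'$ and $s\le s_0/2$, and write $\sup_{B(x,s)}w=ts$. The Lipschitz constant of $w$ is bounded independently of $\delta$ and $\ep_0$. Thus $w\ge ts/2$ on a ball of radius $cts$ inside $B(x,2s)$. The mean of $w\geq0$ over $B(x,2s)$ is at most $C\delta s$, so $t^{n+1}\le C\delta$. That is,
\begin{equation}\label{slope}
w\le C\delta^{1/(n+1)}s\quad\mbox{in }N_s(K').
\end{equation}

\smallskip

\emph{Step 3: conclusion.} For small $\ep$, the function $\zeta':=\zeta(K',\ep)$ satisfies $\zeta'\le\zeta(K,\ep_0)$, and hence $v^{\zeta'}-u\le w$. By \eqref{mass} and \eqref{slope},
\[
|N_\ep(K')|\le C\delta^{1/(n+1)}\ep .
\]
Letting $\ep\to0$ gives $\Hm^{n-1}(K')\le C\delta^{1/(n+1)}$. Thus $\Hm^{n-1}(K)\le2\delta+C\delta^{1/(n+1)}$, and $\delta$ was arbitrary.
\end{proof}

\begin{remark}\label{optimal}
For $k\ge3$, Mooney \cite{M1} constructed convex solutions of $\det D^2w=1$ in domains of $\R^k$ whose singular sets have dimension arbitrarily close to $k-1$. Such a function is locally a uniform limit of smooth convex solutions. Regarded as a function on $\R^k\times\R^{n-k}$, it is therefore a viscosity solution of $\sigma_k(D^2u)=1$. Its singular set has dimension arbitrarily close to $n-1$.
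\end{remark}

\begin{remark}
As in \cite{M1}, Theorem~\ref{sharp} implies that solutions of \eqref{hess} belong to $W^{2,1}_{\mathrm{loc}}$. Indeed, locally $|D^2u|\le\Delta u\le C\Hm^{n-1}$ as measures, so $D^2u$ gives no mass to $\Sigma$.
\end{remark}

\end{document}
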